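# Lifting words primitively, and a superlinear lower bound for laws of symmetric groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** In a finitely generated free group, every element of length $n$ that is not a proper power belongs to a basis of a subgroup of index $O(n^{2/3}\log^9 n)$. Consequently, every law of the symmetric group $S_N$ has length at least $N^{3/2-o(1)}$. The best previous bounds for both problems were linear. For words without high powers, the exponents improve to $1/2$ and $2$.

## 1. Introduction

Scott [Sc] proved that a closed geodesic on a hyperbolic surface lifts to a simple curve in some finite cover. For compact surfaces, Patel [Pa] bounded the degree of the cover linearly in the length of the curve, and Gaster [Ga] showed that this is optimal.

One motivation for such bounds is quantitative residual finiteness [Ri]: how large a cover is needed to detect that a curve is nontrivial? By Gaster's theorem, simple lifts cannot give a sublinear answer. We show that for free groups the answer is nevertheless sublinear, with a power saving.

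Let $F$ be the free group on a finite set $A$, with $r=|A|\ge2$. An element of a free group is *primitive* if it belongs to a basis. For $1\ne w\in F$ put

$$d_{\rm prim}(w)=\min\{[F:H] : w\in H,\ w \text{ is primitive in }H\},\qquad D(w)=\min\{[F:H] : w\notin H\}.$$

The *primitivity index* $d_{\rm prim}$ was introduced by Gupta and Kapovich [GK] as the free-group analogue of the simple lifting degree. Let $\alpha(N)$ be the length of the shortest nontrivial two-variable law of $S_N$. A word $w$ is a law of $S_N$ exactly when $D(w)>N$.

### Previous results

- The known general bound for the primitivity index is $d_{\rm prim}(w)\le |w|$ [GK, KS]. Gupta and Kapovich asked whether the simplicity index, which is at most $d_{\rm prim}$, is sublinear for random words.
- Buskin [Bu] proved $D(w)\le |w|/2+2$. In 2026, Beker, Milićević and Mrazović [BMM] improved this in rank two to $D(w)\le \frac25|w|+O(1)$, that is, $\alpha(N)\ge\frac52N-O(1)$. They note that superlinearity of $\alpha$ is open.
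- Bradford and Thom [BT, Problem 4.3] ask for a lower bound on $\alpha(N)$ of the form $\Omega(N\log N)$ or $\Omega(N^2)$.
- For the special words $uv^{-1}$ with $u,v$ positive, Robson [Ro] proved $D=O(\sqrt{|u|+|v|})$.
- In the other direction, Kozma and Thom [KT] proved $\alpha(N)\le\exp(O(\log^4N\log\log N))$.

### New results

Throughout, implied constants depend only on $r$.

**Theorem 1.** *If $w\in F$ has length $n\ge2$ and is not a proper power, then*
$$d_{\rm prim}(w)=O(n^{2/3}\log^9 n).$$

Some hypothesis on powers is necessary, since $d_{\rm prim}(a^n)=n$ for $a\in A$.

**Theorem 2.** *Every $w\in F$ of length $n\ge 2$ satisfies $D(w)=O(n^{2/3}\log^9n)$. Hence there is $c>0$ such that, for all $N\ge 2$,*
$$\alpha(N)\ge c\,\frac{N^{3/2}}{(\log N)^{27/2}}.$$

In particular, on a fixed compact hyperbolic surface with nonempty geodesic boundary, every closed geodesic of length $L$ has a non-closed lift to a cover of degree at most $L^{2/3+o(1)}$.

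**Theorem 3.** *Let $w$ be cyclically reduced of length $n\ge3$, and let $2\le k\le n$. If no nonempty subword of $w$ is a $k$-th power, then*
$$d_{\rm prim}(w)\le\sqrt{kn}\,\exp\big(O(\sqrt{\log n\log\log n})\big).$$

Since $D\le2d_{\rm prim}$, a law of $S_N$ containing no $k$-th power has length at least $N^{2-o(1)}/k$. With high probability, a random reduced word of length $n$ contains no $k$-th power for some $k=O(\log n)$. Its primitivity index is therefore at most $n^{1/2+o(1)}$, which answers the question of Gupta and Kapovich. We do not prove the quadratic lower bound for arbitrary laws.

### The method

We start with a circle labelled $w$ and compress it while keeping $w$ primitive.

Take a random $q$-sheeted cover of the rose and cut two of its edges. A subword that enters through a cut typically travels nearly $q$ steps before it leaves. So many long subwords can be threaded through the same $q$ vertices. After leaving, they separate as soon as their continuations differ.

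For suitable exit times, $P$ subwords separate within about $P$ letters unless their continuations are periodic. Thus $P$ subwords of length $P^2$ should cost about $P^2$ vertices in all. The periodic parts need two further operations. Some are wrapped around short cycles, and the rest are threaded through further random covers.

We use Stallings graphs [St]. Gluing graphs that read subwords, exploiting edges traversed only once, and wrapping powers of a letter around short cycles all appear in earlier work; see [Bu, BMM, KS].

From now on $n$ is sufficiently large, and logarithms are natural.

## 2. Graphs and periodic words

Graphs are finite, and their edges are oriented and labelled by $A$. Every path therefore reads a word in $A^{\pm1}$. The *size* of a graph is its number of edges. A graph is *folded* if no letter of $A^{\pm1}$ can be read in two ways from the same vertex.

We use the following standard facts [St]. If $\Gamma$ is connected and folded, then reading labels embeds $\pi_1\Gamma$ in $F$. By adding edges, one can complete $\Gamma$ to a cover of the rose. So $\pi_1\Gamma$ is a free factor of a subgroup whose index is the number of vertices of $\Gamma$.

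A connected folded graph *carries* $w$ if some closed path reading $w$ is primitive in its fundamental group. Such a graph has at least as many edges as vertices, so

$$\Gamma\text{ carries }w\quad\Longrightarrow\quad d_{\rm prim}(w)\le\operatorname{size}(\Gamma).$$

If $w$ is cyclically reduced, the circle labelled $w$ carries $w$.

An *arc* is a nonempty reduced path whose interior vertices have degree two and are distinct from each other and from its endpoints. A *packing* of nonempty reduced words $u_1,\dots,u_R$ is a folded graph, possibly disconnected, with paths $\gamma_i$ reading $u_i$ whose $2R$ endpoints are distinct vertices of degree one. We always discard components that contain no $\gamma_i$.

**Lemma 4 (substitution).** *Suppose that $\Gamma$ carries $w$. Let $\beta_1,\dots,\beta_R$ be edge-disjoint arcs of $\Gamma$, and take a packing of their labels. Delete the interior of each $\beta_i$, and glue the endpoints of $\gamma_i$ to those of $\beta_i$. The resulting graph $\Gamma'$ carries $w$.*

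*Proof.* Each deleted half-edge at an endpoint is replaced by one reading the same letter, so $\Gamma'$ is folded. It is also connected.

A reduced path cannot pass through a vertex of degree one. Hence the first edge $e_i$ of $\gamma_i$ is used once by $\gamma_i$ and by no other $\gamma_j$.

Form $\Gamma''$ from $\Gamma'$ by restoring the arcs $\beta_i$ and deleting the open edges $e_i$. The map $\Gamma''\to\Gamma'$ that sends $\beta_i$ to $\gamma_i$ and fixes everything else is a homotopy equivalence. An inverse sends $e_i$ to $\beta_i$ followed by the reverse of the rest of $\gamma_i$. Since $\Gamma$ is a subgraph of $\Gamma''$, the group $\pi_1\Gamma$ maps isomorphically onto a free factor of $\pi_1\Gamma'$. ∎

A word $z_1\cdots z_m$ has *period* $d\ge 1$ if $z_i=z_{i+d}$ whenever both are defined. It is *$P$-periodic* if it has a period at most $P$. If in addition $m\ge2P$ and its least period is $d$, its *pattern* is the cyclic word formed by any $d$ consecutive letters.

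The Fine–Wilf theorem [FW] says that a word with periods $d,d'$ and length at least $d+d'$ has period $\gcd(d,d')$. It has two immediate consequences.

**(F1)** Let $z$ be $P$-periodic with pattern $v$. Every subword of $z$ of length at least $2P$ has pattern $v$, and any two occurrences of that subword in $z$ are a multiple of $|v|$ apart.

**(F2)** If $xy$ and $yz$ are $P$-periodic and $|y|\ge2P$, then $xyz$ is $P$-periodic.

## 3. A path in a random cover rarely returns

Let $B$ be the graph on $\{1,\dots,q\}$ defined by $r$ independent uniform permutations, one for each letter of $A$. Fix a reduced word $a_1\cdots a_\ell$, and read it from an independent uniform vertex $x_0$. Let $x_0,\dots,x_\ell$ be the vertices visited. Let $e_1,\dots,e_\ell$ be the edges used, ignoring the direction of travel.

The usual exposure argument (see, for example, [Eb]) bounds the probability of a return by $O(\ell^2/q)$. We need a bound that is nearly linear in $\ell$.

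**Lemma 5.** *If $q\ge2\ell$, then*
$$\Pr\big(e_1\in\{e_2,\dots,e_\ell\}\big)\le \frac{20\,\ell(1+\log\ell)}{q}.$$

*Proof.* Call an index $s$ *single* in an interval $I\ni s$ if $e_s\neq e_t$ for all other $t\in I$. We first show that, for $i<s<j$,

$$\Pr\big(e_i=e_j\text{ and }s\text{ is single in }[i,j]\big)\le\frac1{q-\ell}\le \frac2q. \tag{1}$$

The vertex $x_{i-1}$ is uniform and independent of $B$. Condition on it and reveal $e_i,\dots,e_{s-1}$. Put $y=x_i$ if $a_j=a_i$, and $y=x_{i-1}$ otherwise. If $e_i=e_j$, then $x_j=y$.

Next reveal the path from $y$ that reads $(a_{s+1}\cdots a_j)^{-1}$, and let $z$ be its endpoint. On the event in (1), the edge $e_s$ has not been revealed and it ends at $z$. Given what has been revealed, the far end of an unrevealed edge at $x_{s-1}$ is uniform among at least $q-\ell$ vertices. This proves (1).

Call a pair $i<j$ a *witness* if $e_i=e_j$ and at least half of the indices strictly between $i$ and $j$ are single in $[i,j]$. By (1) and Markov's inequality, each pair is a witness with probability at most $4/q$. This also holds for $j=i+1$: the word is reduced, so $e_i=e_{i+1}$ forces $e_i$ to be a loop. Therefore

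$$X=\sum_{\text{witnesses }i<j}\frac1{j-i}\qquad\text{satisfies}\qquad \mathbb EX\le\frac{4\ell(1+\log\ell)}q .$$

Call an interval *crowded* if more than half of its indices are not single in it. If $i<j$ are consecutive occurrences of an edge and the open interval $(i,j)$ is not crowded, then $i<j$ is a witness.

Suppose that a crowded interval exists, and let $I$ be a minimal one. An edge that occurs $m\ge2$ times in $I$ gives $m-1\ge m/2$ pairs of consecutive occurrences. So $I$ contains more than $|I|/4$ such pairs. By minimality they are all witnesses, and so $X>1/4$. Thus a crowded interval exists with probability at most $16\ell(1+\log\ell)/q$.

If no interval is crowded and $e_1$ first recurs at time $j$, then $1<j$ is a witness. This has probability at most $4\ell/q$. ∎

To *cut* an edge $x\to y$, replace it by two edges $x\to x'$ and $y'\to y$ with the same label, where $x'$ and $y'$ are new vertices of degree one.

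A random *mixer of order $q$* is obtained from $B$ by choosing independent uniform edges $f,g$ and cutting both. If $f=g$, nothing is cut. The two new vertices coming from $f$ are *entrances*, and the two coming from $g$ are *exits*. All four are called *ports*. A mixer is folded, and its size is between $rq$ and $rq+2$.

A *passage* of a reduced word $U$ through a mixer is a path from an entrance to an exit that reads the letters of $U$ in some interval of positions $[s,t]$. In a given mixer, either one of $s$ and $t$ determines the passage. Indeed, the letter in position $s$ determines the entrance, the graph is folded, and a reduced path stops at the next port it reaches. The argument for $t$ is symmetric.

Suppose that $q\ge80\ell(1+\log\ell)$ and $0<t-s<\ell$. Then

$$\Pr\big([s,t]\text{ is a passage}\big)\ge\frac1{2r^2q}. \tag{2}$$

To see this, apply Lemma 5 to the subword and to its inverse. In expectation, at least $q/2$ starting vertices in $B$ give a path that uses each of its first and last edges only once. For each such path, these edges are $f$ and $g$ with probability $(rq)^{-2}$, and these events are disjoint.

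## 4. Threading many words through the same mixers

Let $1\le P\le\ell\le n$ be integers and let $\rho>0$. Let $u_1,\dots,u_R$ be nonempty reduced words, each of length at most $\ell$, with total length at most $n$. We consider two settings.

**(A)** We have $R\le\rho P$. A word is *small* if it is $P$-periodic.

**(B)** Every $u_i$ is $P$-periodic and has length at least $2P$. For each $v$, at most $\rho|v|$ of the $u_i$ have pattern $v$. A word is *small* if its length is less than $2P$.

In both settings, words of length at most $P$ are small, and smallness passes to subwords and inverses. A word that is not small is *big*. A *key* is a big word all of whose proper prefixes are small. No key is a proper prefix of another.

**Proposition 6.** *In either setting, one can choose $O(\log n)$ disjoint subwords of each $u_i$, called routes, with the following properties. The remaining segments of $u_i$ are called gaps.*

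1. *Every gap is a concatenation of $O(1)$ small words. Every route has a big gap on each side.*
2. *The routes have a packing made of disjoint mixers, of total size $O((1+\rho)\ell\log^4n)$, with a tree attached at each port that is used. The leaves of these trees, other than the ports, are exactly the endpoints of the routes. In each tree, the path from the port to any such leaf reads a key.*
3. *The depth of each tree is at most the size of its mixer.*

*Proof.* **Cores.** Given a word $U$, try to write
$$U=X_1X_2\,M\,Y_2Y_1,\qquad\text{where }X_1,\ X_2,\ Y_1^{-1},\ Y_2^{-1}\text{ are keys}.$$
If this factorization exists, it is unique, and we call $M$ the *core* of $U$. Otherwise we declare the core to be empty. In that case $U$ does not contain four disjoint big subwords, so it is a product of at most three keys and one small word.

In either case, a word whose core has length less than $4P$ is a concatenation of $O(1)$ small words.

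**Stages.** Put $\ell_0=\ell$ and
$$\ell_{j+1}=\max\{P,\ \lceil \ell_j^2/(8\ell)\rceil\}.$$
We perform stages $j=0,1,\dots$ for as long as $\ell_j\ge4P$. For these $j$, induction gives $\ell_j\le4\ell\cdot4^{-2^j}$. Hence $2^j\le\log n$.

Before stage $j$, each $u_i$ will have at most $2^j$ gaps, each with core of length at most $\ell_j$. Initially each $u_i$ is a single gap.

At stage $j$, put
$$h=\ell_{j+1},\qquad q=\lceil80\ell_j(1+\log\ell_j)\rceil,\qquad m=\lceil400r^2(q/h)(\log n+2^j\rho)\rceil,$$
and take $m$ new independent random mixers of order $q$. Since $\ell_j^2/h\le8\ell$, their total size is $O((1+\rho)\ell\log^3n)$. Summing over the stages gives the size bound in property 2.

Call a gap *active* if its core is longer than $h$. A *candidate* for an active gap is a passage $[s,t]$ through one of the new mixers, with $s$ among the first $h$ positions of the core and $t$ among its last $h$ positions. At least $h^2/2$ such pairs have $s<t$.

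The number of candidates for a given active gap is a sum of $m$ independent variables with values in $[0,h]$. By (2), its mean $\mu$ satisfies
$$\mu\ge \frac{mh^2}{4r^2q}\ge100\,h(\log n+2^j\rho).$$
By Chernoff's inequality, it is at most $\mu/2$ with probability at most $e^{-\mu/(8h)}\le n^{-12}$. There are at most $n$ gaps. We may therefore fix the mixers so that

$$\text{every active gap has more than }50\cdot2^j\rho h\text{ candidates.} \tag{3}$$

**Choosing the routes.** A candidate $[s,t]$ for $U=X_1X_2MY_2Y_1$ has an *exit key*, read forwards from position $t+1$. It also has an *entry key*, read backwards (with letters inverted) from position $s-1$. Because $X_2$ and $Y_2$ are big, both keys exist, and neither reaches $X_1$ or $Y_1$.

Treat the active gaps one at a time, choosing one candidate for each. A candidate is *blocked* if an earlier choice at this stage uses the same mixer and has the same exit key or the same entry key. We count the candidates blocked through their exit key. Recall that, within one mixer, $t$ determines the candidate.

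- In setting (A), two occurrences of a key are more than $P$ apart, since otherwise the key would be $P$-periodic. Each earlier choice thus blocks at most $h/P+1\le2h/P$ candidates. There are at most $2^j\rho P$ earlier choices.
- In setting (B), keys have length $2P$. Let $v$ be the pattern of the current gap. By (F1), only earlier choices from words with pattern $v$ matter. There are at most $2^j\rho|v|$ of them, and each blocks at most $h/|v|+1\le 2h/|v|$ candidates.

So exit keys block at most $2^{j+1}\rho h$ candidates. The same holds for entry keys. By (3), an unblocked candidate exists. Choose one, and let the new route be its passage together with its two keys.

At each port, attach the prefix tree of the keys used there. These keys are distinct and none is a prefix of another, so they end at distinct leaves. The graph is folded because the routes are reduced words. This gives the packing in property 2.

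**The new gaps.** The route splits $U$ into two gaps. They contain $X_1$ and $Y_1$ respectively, so both are big. The right-hand gap is a suffix of $zY_2Y_1$ with $|z|<h$. By uniqueness of the factorization, its core is empty or lies in $z$. The left-hand gap is symmetric.

This completes the induction. After the last stage all cores are shorter than $4P$, which gives property 1.

**Depth.** In setting (B), keys have length $2P\le q$.

In setting (A), an exit key with its last letter removed is $P$-periodic. So is $Y_2$ with its first letter removed. If the former contained the first $2P+1$ letters of $Y_2$, then (F2) would make $Y_2$ small. Hence exit keys have length at most $h+2P\le q$. The same holds for entry keys. This gives property 3. ∎

## 5. Proof of Theorem 3

Put $T=\exp\sqrt{\log n\log\log n}$. We maintain a graph that carries $w$ and consists of mixers together with $R$ edge-disjoint *live* arcs. The live arcs have length at most $\ell$ each and at most $n$ in total, and they read subwords of $w^{\pm1}$.

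Start with the circle labelled $w$, cut into $R\le2\sqrt{n/k}$ arcs of length at most $\ell=\lceil\sqrt{kn}\rceil$.

While $\ell\ge kT$, apply Proposition 6(A) to the live arcs with
$$P=\lfloor\ell/(kT)\rfloor,\qquad\rho=R/P,$$
and substitute the packing using Lemma 4. The new mixers have total size $O((\ell+kTR)\log^4n)$.

A $P$-periodic subword of $w^{\pm1}$ has length less than $kP$. So small words and keys have length at most $kP\le\ell/T$. The gaps and trees therefore split into $O(R\log n)$ arcs of length at most $\lfloor\ell/T\rfloor$. These become the live arcs.

There are at most $\log n/\log T$ rounds, and $(\log n)^{\log n/\log T}=T$. Hence $R\le\sqrt{n/k}\;T^{O(1)}$ throughout. All the mixers together have size at most $\sqrt{kn}\,T^{O(1)}$. The final live arcs have total length at most $kTR$, which obeys the same bound. ∎

## 6. Wrapping a periodic path

For general words, gaps and keys can contain very long periodic subwords. The next lemma deals with those in the gaps.

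**Lemma 7.** *Suppose that $\Gamma$ carries $w$. Let $\lambda:[0,L]\to\Gamma$ be a reduced path with $P$-periodic label, where $2P\le L\le3n$, whose endpoints are distinct vertices of degree one. Suppose that $\lambda$ has one or two disjoint subpaths, called stretches, such that:*

- *each stretch is an arc of $\Gamma$ whose edges $\lambda$ uses at no other time;*
- *the rest of $\lambda$ has total length at most $16P$.*

*Then one obtains a graph carrying $w$ by deleting the interiors of the stretches and attaching new arcs of total length $O(P\log^2n)$. The new arcs are attached only at the endpoints of $\lambda$ and of the stretches.*

*Proof.* Let $d\le P$ be a period of the label, and let $b\in\{1,2\}$ be the number of stretches. Let $J\subset[0,L]$ be the complement of the open parameter intervals of the stretches. It is a union of $b+1$ closed intervals of total length at most $16P$.

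The difference set $J-J$ contains $O(P/d)$ nonzero multiples $md$ of $d$. Each such $m$ has $O(\log n)$ prime factors. By Chebyshev's estimate, some prime $p=O((P/d)\log^2n)$ divides none of these $m$. Thus $J$ embeds in the circle $C=\mathbb R/pd\,\mathbb Z$. Label $C$ periodically, in agreement with $\lambda$.

Form $\Gamma'$ from $\Gamma\sqcup C$ by identifying $\lambda(t)$ with $t\bmod pd$ for all $t\in[0,L]$. The set $J$ embeds in $C$, and each interior point of a stretch is visited only once. So $\Gamma'$ is obtained from $\Gamma$ by deleting the $b$ open stretches and attaching the $b+1$ components of $C\setminus J$ as new arcs. Their total length is at most $pd$.

Each end of a new arc either replaces an end of a stretch reading the same letter, or continues the reduced path $\lambda$ at a vertex of degree one. Hence $\Gamma'$ is folded. It is connected, and $\operatorname{rank}\pi_1\Gamma'=\operatorname{rank}\pi_1\Gamma+1$.

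Let $\Gamma\vee C$ be the wedge identifying $\lambda(0)$ with $0$. The map $\Gamma\vee C\to\Gamma'$ is a composition of Stallings folds, performed edge by edge along $\lambda$. It is therefore surjective on fundamental groups. A surjection between free groups of the same finite rank is an isomorphism. So $\pi_1\Gamma$ is a free factor of $\pi_1\Gamma'$. ∎

## 7. Proof of Theorem 1

The primitivity index is invariant under conjugation, so assume that $w$ is cyclically reduced. Put
$$P=\lceil n^{1/3}\rceil,\qquad K=P\log n.$$
In this section, "periodic" means $P$-periodic.

### Step 1. Thread the circle through mixers

Cut the circle labelled $w$ into at most $P$ arcs of length at most $P^2$. Apply Proposition 6(A) with $\rho=1$, and then Lemma 4. We obtain a graph $\Gamma_1$ that carries $w$ and consists of:

- mixers of total size at most $V$, where $P^2\le V=O(P^2\log^4n)$;
- trees attached at the ports, with $O(K)$ leaves in all;
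- *corridors*, the maximal segments of the original circle outside the routes.

The corridors can be partitioned into $O(K)$ periodic *pieces*. If there is at least one route, then each corridor joins two leaves. It contains a big gap, so it is not periodic. If there is no route, then $\Gamma_1$ is the original circle, which we regard as one corridor.

### Step 2. Compress the corridors

Extend each piece of length at least $2P$ in both directions, keeping its least period, as far as it can be read in $\Gamma_1$. Call the resulting paths *lines*. We identify lines that differ only in parametrization or direction. There are $O(K)$ lines. By (F1) and foldedness, any $2P$ consecutive edges of a line determine it.

**Claim.** *Every line is finite. If there is a route, then each line consists of at most $4P$ tree edges and one or two subpaths of corridors, called its portions. A portion with fewer than $2P$ edges starts at an end of its corridor.*

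Suppose first that there is no route. A line of length at least $n+P$ would have both period $n$ and a period $d\le P<n$. By Fine–Wilf, $w$ would be a proper power. So every line is finite, and we regard it as a single portion.

Now suppose that there is a route. A line cannot traverse a whole corridor or a whole path from a leaf to a port, since neither is periodic. So it leaves its original corridor through at most one end. It then climbs a tree without reaching the port, and may descend along another branch. If it reaches another leaf, it may enter a corridor, where it must end.

If the climb had more than $2P$ edges, it would overlap the longest proper prefix of the leaf's key in at least $2P$ letters. By (F2), that key would be periodic, which is false.

If the descent had more than $2P$ edges, its first $2P$ edges would lie on a path from the port that reads a proper prefix of a key. That path is periodic. By (F1) and foldedness, the line would have arrived along it from the port, whereas it arrived from another branch. This proves the claim.

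A nonempty finite reduced path is neither a nontrivial shift of itself nor its own reverse. Consequently:

> $(*)$ A given path of $2P$ edges occurs at most once in the lines, counting both directions.

Extend each line by $2P$ further letters at both ends, keeping its least period. To do so, attach at each vertex the prefix tree of the extensions that start there. By maximality of the lines, the first letter of an extension cannot be read at that vertex in $\Gamma_1$. So the resulting graph $\Gamma_2\supset\Gamma_1$ is folded, and it carries $w$.

A vertex together with an extension word determines the line and the end being extended. All extensions have the same length. Thus the ends of the extended lines are distinct vertices of degree one.

From each portion of length greater than $4P$, remove $2P$ edges at both ends, and call what remains a *stretch*. We check that a vertex $x$ of a stretch is visited only once by all the lines together.

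The vertex $x$ is at distance at least $2P$ from both ends of its portion $Q$, and hence from the ends of its corridor. By the claim, any visit to $x$ belongs to a portion with at least $2P$ edges. The visit therefore lies in a subpath of that portion with exactly $2P$ edges. Up to direction, this is also a subpath of $Q$. By $(*)$, it is the original visit.

It follows that the stretches are pairwise disjoint arcs of $\Gamma_2$, and that each is used once, by its own line only. Outside its stretches, an extended line has at most $4P$ tree edges, $8P$ corridor edges and $4P$ extension edges.

Apply Lemma 7 in turn to each extended line that has a stretch. Each application leaves the other lines intact, and does not change the degrees of their endpoints or of the vertices on their stretches.

We obtain a graph $\Gamma_3$ that carries $w$. Each piece either was shorter than $2P$, or lay on a line of which at most $16P$ edges remain. So, apart from the mixers and trees of Step 1, the size of $\Gamma_3$ is
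$$O(KP\log^2n)=O(P^2\log^3n).$$

### Step 3. Compress the trees

The trees of Step 1 are still present in $\Gamma_3$. Other edges meet them only at ports, at leaves, and at the $O(K)$ vertices where extensions were attached. Subdivide the trees at all these vertices, at their branch points, and at the parents of their leaves. This gives $O(K)$ arcs of $\Gamma_3$.

The arcs shorter than $2P$ have total length $O(KP)$. Call the others *long*, and orient them away from the ports. A long arc lies on a path from a port that reads a proper prefix of a key. That path is periodic, and by (F1) it has the same pattern as the arc.

Fix a pattern $v$. It has $|v|$ rotations, and the graph is folded. So in any one tree, the long arcs with pattern $v$ lie on at most $|v|$ paths starting at the port. By property 3 of Proposition 6, each of these paths is no longer than the size of the corresponding mixer. Each mixer has at most four trees. Hence

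$$\text{the long arcs with pattern }v\text{ have total length at most }4|v|V. \tag{4}$$

Divide the long arcs into $O(\log n)$ classes, with lengths in $(\ell/2,\ell]$ for powers of two $\ell\le2P^2$. By (4), each class satisfies setting (B) with $\rho=8V/\ell$. Apply Proposition 6(B) and Lemma 4 to each class.

Each class adds mixers of total size $O(V\log^4n)$. In setting (B), gaps and keys have length $O(P)$. So each long arc leaves behind $O(P\log n)$ edges outside the mixers.

The final graph carries $w$, and its size is
$$O\big(V\log^5n+P^2\log^3n+KP\log n\big)=O(n^{2/3}\log^9n).\qquad∎$$

## 8. Proof of Theorem 2

After conjugating, write $w=z^k$, where $z$ is cyclically reduced, is not a proper power, and has length at most $n/k$. By Theorem 1 (or trivially, if $|z|=1$), the element $z$ is primitive in a subgroup $H$ of index $O((n/k)^{2/3}\log^9n)$.

Choose a prime $p=O(\log 2k)$ that does not divide $k$, and a homomorphism $H\to\mathbb Z/p$ sending $z$ to $1$. Its kernel does not contain $w$. Since $k^{-2/3}\log2k$ is bounded, we get
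$$D(w)=O(n^{2/3}\log^9n).$$

Finally, let $w$ be a two-variable law of $S_N$ of length $n$. Then $N<D(w)=O(n^{2/3}\log^9n)$. Either $n\ge N^2$, or $\log n\le2\log N$. In both cases $n\ge cN^{3/2}(\log N)^{-27/2}$. ∎
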